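\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{enumitem}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\Os}{\mathrm{O}^{\#}}

\begin{document}

\title[Period mappings and the Liouville property]
{Period mappings and the Liouville property for even dimensional hypersurfaces}
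\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tB$ be the covering of the space of smooth hypersurfaces of degree $d\ge3$ and even dimension $n\ge2$ on which the periods become single valued. We determine when $\tB$ carries a nonconstant bounded holomorphic function: this happens for quartic surfaces and cubic fourfolds, and in no other case. In particular, the Carath\'eodory distance vanishes identically on the Torelli spaces of surfaces of degree at least five, and of Calabi--Yau hypersurfaces of even dimension at least four. The proof combines a Liouville theorem for coverings on which complex conjugation commutes with the deck group, with a degeneration to a hypersurface having two exceptional unimodal singularities.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%------------------------------
\section{Introduction}
%------------------------------

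A smooth projective family over a smooth, connected, quasi-projective base $B$ has a period mapping $\Phi:B\to\Gamma\backslash D$, where $\Gamma$ is the monodromy group. The periods become single valued on the \emph{monodromy cover} $\tB\to B$, which is Galois with group $\Gamma$, and there they define a holomorphic map $\widetilde\Phi:\tB\to D$. For curves, abelian varieties and $K3$ surfaces the target is a bounded symmetric domain, and its coordinates provide $\tB$ with many bounded holomorphic functions.

When $D$ is not Hermitian symmetric this source of functions disappears. Still, the image of $\widetilde\Phi$ is horizontal, and in several respects it resembles a subvariety of a bounded domain. It is negatively curved \cite{GS}, and its closure is a Stein space (see \cite[Theorem 1.2]{LS2}). Griffiths conjectured in 1970 that it can be placed in a bounded domain \cite[(10.1)]{G1}. Behind that conjecture lies a more basic problem, in which the functions are not required to separate points or to be built from periods.

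\begin{question*}
Does $\tB$ carry any nonconstant bounded holomorphic function?
\end{question*}

A complex space on which there is no such function is called \emph{Liouville}. The question is the Hodge theoretic case of the Liouville problem for Galois coverings, which is surveyed in \cite{LZ}. Nilpotent coverings of quasi-projective varieties are Liouville \cite{Lin}, and so are polycyclic coverings of compact K\"ahler manifolds \cite{Ka}. Monodromy groups, however, are rarely amenable. A nonamenable covering always has nonconstant bounded \emph{harmonic} functions \cite{LyS}, so potential theory alone cannot show that it is Liouville. In this paper we answer the question for the universal family of hypersurfaces of any degree and any even dimension.

\subsection{Bounded functions on monodromy covers}

Fix an even integer $n=2m\ge2$ and a degree $d\ge3$. From now on $B$ is the affine variety of forms $F$ of degree $d$ that define a smooth hypersurface $X_F\subset\bP^{n+1}$, and $\Gamma$ is the monodromy group of the primitive middle cohomology. Our main result is the following.

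\begin{theorem}\label{T:main}
The monodromy cover $\tB$ carries a nonconstant bounded holomorphic function if and only if $(n,d)=(2,4)$ or $(4,3)$.
\end{theorem}

The two exceptions are the quartic surfaces and the cubic fourfolds, whose period domains are bounded symmetric domains of type IV. By the \emph{Torelli space} we mean a connected component of the moduli space of hypersurfaces with a marking of the primitive cohomology. It is a quotient of $\tB$. Since a bounded holomorphic function pulls back to one, we obtain

\begin{corollary}\label{C:main}
Let $(n,d)\ne(2,4),(4,3)$. Every reduced complex space that receives a holomorphic map from $\tB$ with dense image is Liouville. In particular, every holomorphic map from the Torelli space, or from the closure of $\widetilde\Phi(\tB)$ in $D$, to a bounded domain is constant.
\end{corollary}

\begin{remark}[\emph{Bounded realizations}]
The corollary excludes a bounded realization of these period images in any system of holomorphic coordinates. It applies to the Calabi--Yau hypersurfaces, $d=n+2$, for all even $n\ge4$. It was asserted in \cite{LS1} that the completed Torelli space of polarized Calabi--Yau manifolds is a bounded domain of holomorphy. Its authors have since withdrawn their proof of Griffiths' conjecture, and they list boundedness as open in \cite{LS2}. For the hypersurfaces above, the completion does not have even one nonconstant bounded holomorphic function.
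\end{remark}

\begin{remark}[\emph{Odd dimension}]
We do not settle the question for non-classical families of odd dimension, such as the quintic threefolds. There complex conjugation changes the sign of the symplectic form, and the method below does not apply.
\end{remark}

\subsection{The role of complex conjugation}

The analytic input is a general criterion that makes no assumption on the size of the deck group.

\begin{theorem}\label{T:crit}
Let $\tY\to Y$ be a connected Galois covering of a smooth quasi-projective variety. If there is an antiholomorphic map $\sigma:\tY\to\tY$ that commutes with all deck transformations, then $\tY$ is Liouville.
\end{theorem}

This is an antiholomorphic counterpart of a theorem of Lin on the action of central deck transformations on bounded holomorphic functions (\cite{Lin}, \cite[Corollary 1.14]{LZ}). The extremal argument used to prove it goes back to Dynkin--Malyutov and Margulis; see \cite[\S1]{LZ}.

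Whether the criterion applies directly to $\tB$ depends on the parity of
\begin{equation}\label{E:e}
  e \ := \ h^{m+1,m-1}+h^{m+3,m-3}+\cdots ,
\end{equation}
which for surfaces is the geometric genus. When $e$ is even, as for quintic surfaces and sextic fourfolds, the results of Ebeling and Beauville show that the complex conjugation of a real hypersurface lies, up to sign, in $\Gamma$. This produces $\sigma$.

When $e$ is odd, as for octic surfaces and quartic fourfolds, conjugation does not lie in $\pm\Gamma$, and most of the work concerns this case. We let the hypersurface acquire a singular point of type $E_{12}$ or $Q_{10}$. The local monodromy is finite, so bounded functions extend to the singular hypersurfaces. The singularity lowers $e$ by one, and so the criterion applies to a suitable family of them. Outside the two exceptional cases, a hypersurface can carry two such points at once. The two resulting Liouville families then meet, and their monodromy groups generate a subgroup of finite index in $\Gamma$. This forces the Liouville property on all of $\tB$.

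%------------------------------
\section{Monodromy covers and real structures}
%------------------------------

In this section we fix notation and prove Theorem \ref{T:crit}. The results that we quote on vanishing cycles and arithmetic groups are stated in Appendix \ref{S:app}.

\subsection{The primitive lattice}

Choose a base point $b\in B$ with real coefficients. Equip $H=H_n(X_b,\bZ)$ with the unimodular form
\[
  (\alpha,\beta) \ := \ (-1)^m\,\alpha\cdot\beta .
\]
With this sign, vanishing cycles have square $2$. We use the same sign for Milnor lattices. Let $h\in H$ be the class of a linear section, and let $L=h^\perp$. This is the kernel of $H\to H_n(\bP^{n+1},\bZ)$. The lattices $L$ form a local system $\bL$ on $B$, with monodromy group $\Gamma\subset\mathrm{O}(L)$.

Poincar\'e duality gives $L$ a Hodge structure of weight $n$. By the Hodge--Riemann relations, the form is definite of sign $(-1)^{p-m}$ on the real points of $L^{p,q}+L^{q,p}$. Thus the real points of
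\begin{equation}\label{E:neg}
  \bigoplus_{p-m\ \mathrm{odd}} L^{p,q}
\end{equation}
form a maximal negative definite subspace of $L_\bR$. Its dimension is $2e$.

For a nondegenerate even lattice $\Lambda$, let $\Os(\Lambda)$ be the group of isometries that act trivially on $\Lambda^\vee/\Lambda$ and preserve the orientation of the maximal negative definite subspaces of $\Lambda_\bR$.

\subsection{Complex conjugation}

Conjugation of the coordinates is an antiholomorphic map $c:X_F\to X_{\overline F}$. It preserves the orientation because $n$ is even, and it multiplies the class of a linear section by $(-1)^m$. So the isometries
\[
  g_F \ := \ (-1)^m c_* \,:\, \bL_F \ \to \ \bL_{\overline F}
\]
identify $\bL$ with its pullback under $F\mapsto\overline F$. At the base point we obtain an involution $g=g_b$ of $H$ that fixes $h$. Its complex linear extension exchanges $L^{p,q}$ and $L^{q,p}$.

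\begin{lemma}\label{L:or}
Suppose that $\Lambda$ carries a Hodge structure of weight $n$, polarized with the signs above, and that $g$ is an isometric involution exchanging $\Lambda^{p,q}$ and $\Lambda^{q,p}$. Let $2r$ be the negative index of $\Lambda$. Then $g$ preserves the orientation of the maximal negative definite subspaces if and only if $r$ is even.
\end{lemma}

\begin{proof}
The involution preserves the analogue of \eqref{E:neg} and fixes none of its summands. Hence it has trace $0$ and determinant $(-1)^r$ on that subspace.
\end{proof}

\begin{lemma}\label{L:disc}
Let $S\subset H$ be a nondegenerate $g$--stable sublattice, and put $\Lambda=S^\perp$. If $g$ acts trivially on $S^\vee/S$, then it acts trivially on $\Lambda^\vee/\Lambda$.
\end{lemma}

\begin{proof}
Let $S'$ be the saturation of $S$. As $H$ is unimodular, $\Lambda^\vee/\Lambda$ is equivariantly isomorphic to $S'^\vee/S'$. This is a subquotient of $S^\vee/S$.
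\end{proof}

\subsection{The Liouville criterion}

A bounded plurisubharmonic function on a smooth connected quasi-projective variety extends to a smooth compactification, and is therefore constant.

\begin{proof}[Proof of Theorem \ref{T:crit}]
Let $\mathscr{P}$ be the set of pluriharmonic functions $\tY\to[-1,1]$. It is locally equicontinuous, and compact for locally uniform convergence. If $\psi\in\mathscr{P}$, then $\psi\circ\sigma\in\mathscr{P}$. Hence
\[
  u(x) \ := \ \max_{\psi\in\mathscr{P}}\,\big(\psi(x)-\psi(\sigma x)\big)
\]
is a bounded continuous plurisubharmonic function. The deck group preserves $\mathscr{P}$ and commutes with $\sigma$, so $u$ descends to $Y$. It is therefore a constant $a\ge0$.

Choose $\psi\in\mathscr{P}$ that attains the maximum at some point. The pluriharmonic function $\psi-\psi\circ\sigma$ is at most $a$ everywhere and equals $a$ at that point. By the maximum principle it is identically $a$. Then
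\[
  ja \ = \ \psi(x)-\psi(\sigma^jx) \ \le \ 2 \qquad\text{for all } j\ge1 ,
\]
and so $a=0$. Since $\mathscr{P}=-\mathscr{P}$, every bounded pluriharmonic function is $\sigma$--invariant. In particular, a bounded holomorphic function $\phi$ equals the antiholomorphic function $\phi\circ\sigma$. It follows that $\phi$ is constant.
\end{proof}

We will use the criterion in the following form.

\begin{corollary}\label{C:crit}
Let $Y$ be a smooth connected quasi-projective variety defined over $\bR$, with a real point $y_0$. Let $\bL$ be a local system of lattices on $Y$, and let $g_y:\bL_y\to\bL_{\bar y}$ be an isomorphism of $\bL$ with its pullback under conjugation. Let $G$ be the monodromy group at $y_0$. If $\gamma_0\,g_{y_0}$ commutes with $G$ for some $\gamma_0\in G$, then the monodromy cover of $Y$ is Liouville.
\end{corollary}

\begin{proof}
Consider the covering space of $Y$ formed by the pairs $(y,\iota)$, where $\iota:\bL_y\to\bL_{y_0}$ is an isomorphism. The monodromy cover is the component of $(y_0,\mathrm{id})$, and $G$ acts by composition on the left. The map
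\[
  \sigma(y,\iota) \ = \ \big(\bar y,\ \gamma_0\,g_{y_0}\circ\iota\circ g_y^{-1}\big)
\]
is antiholomorphic and commutes with $G$. It sends $(y_0,\mathrm{id})$ to $(y_0,\gamma_0)$, so it preserves that component. Now apply Theorem \ref{T:crit}.
\end{proof}

%------------------------------
\section{Proof of the Liouville property}
%------------------------------

Here we prove Theorem \ref{T:main}, assuming a statement about degenerations (Theorem \ref{T:deg}) that is established in \S\ref{S:deg}. For quartic surfaces and cubic fourfolds, $\widetilde\Phi$ is a nonconstant map to a bounded domain, so $\tB$ is not Liouville. For cubic surfaces $\Gamma$ is finite, so $\tB$ is quasi-projective and Liouville. We exclude these three cases from now on.

\subsection{The case that $e$ is even}

Lemma \ref{L:or}, and Lemma \ref{L:disc} with $S=\bZ h$, show that $g\in\Os(L)$. By Theorem \ref{T:beauville} this group is $\Gamma$. So Corollary \ref{C:crit} applies to $B$ with $\gamma_0=g^{-1}$, and $\tB$ is Liouville.

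\begin{remark}[\emph{Cocompact examples}]
The same argument applies to a general real pencil of hypersurfaces, because its monodromy group is $\Gamma$. The local monodromies have order two. Filling in the punctures of the monodromy cover therefore gives a Liouville Riemann surface on which $\Gamma$ acts properly and cocompactly. Thus the noncompactness of $B$ is not the cause of the phenomenon.
\end{remark}

\subsection{The case that $e$ is odd}\label{S:odd}

For surfaces of degree $5$, $6$, $7$ we have $e=4$, $10$, $20$, and for cubic sixfolds we have $e=8$. So if $e$ is odd we are in one of the cases
\begin{equation}\label{E:cases}
  \text{(I)}\ \ n=2,\ d\ge8; \qquad
  \text{(II)}\ \ n\ge4,\ d\ge4; \qquad
  \text{(III)}\ \ n\ge8,\ d=3 .
\end{equation}
Write the coordinates of $\bP^{n+1}$ as $(x_0:x_1:y)$, with $y=(y_1,\dots,y_n)$. Put $p_0=(1:0:0)$ and $p_1=(0:1:0)$. Let $A$ be the vector space of linear forms. Given a form $F$ of degree $d$ and $\lambda\in A$, set
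\[
  F_\lambda \ := \ F+x_1^{d-1}\lambda .
\]
We write $U$ for the hyperbolic plane.

\begin{theorem}\label{T:deg}
Suppose that $e$ is odd and that \eqref{E:cases} holds. There is a real form $F$ of degree $d$, symmetric in $x_0$ and $x_1$, with the following properties.
\begin{enumerate}[label=\emph{(\roman*)},itemsep=3pt,leftmargin=28pt]
\item
The singular points of $X_F$ are $p_0$ and $p_1$, and $F+t_0x_0^d+t_1x_1^d\in B$ for all small nonzero $t_0,t_1$. Take the base point $b$ to be such a form, with $t_0=t_1=t>0$.
\item
The Milnor lattices $M_0,M_1\subset L$ of $p_0,p_1$ are mutually orthogonal. They are isometric to $E_8\oplus U^2$ in case \emph{(I)}, and to $E_6\oplus U^2$ otherwise. The monodromies $T_i$ around $t_i=0$ have the same finite order $k$.
\item
The set $Y\subset A$ of those $\lambda$ for which $p_0$ is the only singular point of $X_{F_\lambda}$ is Zariski open. There is a Zariski open set $\sU\subset A\times\bC$, defined over $\bR$ and containing $Y\times\{0\}$, such that $\sU\cap\{\tau\ne0\}$ is the preimage of $B$ under
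\[
  (\lambda,\tau) \ \mapsto \ F_\lambda+\tau^kx_0^d .
\]
The pullback of $\bL$ extends to a local system on $\sU$.
\item
Identify the fibre over $(tx_1,0)$ with $L$ along the real segment from $(tx_1,0)$ to $(tx_1,t^{1/k})$, and put $\Lambda_i=L\cap M_i^\perp$. The monodromy group $\Gamma_0\subset\Gamma$ of the restriction to $Y\times\{0\}$ acts trivially on $M_0$, and acts on $\Lambda_0$ as the full group $\Os(\Lambda_0)$.
\item
The involution $g$ preserves $M_0$ and $\Lambda_0$, and $g|_{\Lambda_0}\in\Os(\Lambda_0)$.
\end{enumerate}
\end{theorem}

Exchanging $x_0$ and $x_1$ gives a second family, with monodromy group $\Gamma_1$, for which the analogous statements hold. Now let $\phi$ be a bounded holomorphic function on $\tB$.

\subsubsection*{Step 1: the boundary families are Liouville}

The isomorphisms $g_F$ extend with the local system to $\sU$. By (iv) and (v) there is $\gamma_0\in\Gamma_0$ such that $\gamma_0g$ is the identity on $\Lambda_0$. The map $\gamma_0g$ also preserves $M_0$, on which $\Gamma_0$ acts trivially. Since $L_\bQ=(M_0\oplus\Lambda_0)_\bQ$, it commutes with $\Gamma_0$. By Corollary \ref{C:crit}, the monodromy cover $\tY$ of $Y$ is Liouville.

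\subsubsection*{Step 2: values at the corner}

Let $\Delta\subset\bC$ be a small disc centered at $0$ and containing $t^{1/k}$. By (ii), the map
\begin{equation}\label{E:bidisc}
  (\Delta^*)^2 \ \to \ B, \qquad
  (\tau_0,\tau_1) \ \mapsto \ F+\tau_0^kx_0^d+\tau_1^kx_1^d ,
\end{equation}
has trivial monodromy. Let $s:(\Delta^*)^2\to\tB$ be the lift that sends $(t^{1/k},t^{1/k})$ to $(b,\mathrm{id})$. For $\gamma\in\Gamma$, the bounded function
\[
  \phi_\gamma(\tau_0,\tau_1) \ := \ \phi\big(\gamma\, s(\tau_0,\tau_1)\big)
\]
extends holomorphically to $\Delta^2$. We claim that
\begin{equation}\label{E:inv}
  \phi_{\gamma\gamma'}(0,0) \ = \ \phi_\gamma(0,0)
  \qquad\text{for all }\gamma\in\Gamma,\ \gamma'\in\Gamma_0\cup\Gamma_1 .
\end{equation}

By (iii), the pullback of $\tB$ to $\sU\cap\{\tau\ne0\}$ extends to a principal $\Gamma$--covering $\widetilde\sU\to\sU$. The pullback of $\phi$ extends to $\widetilde\sU$ by Riemann's theorem. Every component of the preimage of $Y\times\{0\}$ is a copy of $\tY$, so $\phi$ is constant on it by Step 1.

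Now $(\tau_0,\tau_1)\mapsto(\tau_1^kx_1,\tau_0)$ maps $\Delta\times\Delta^*$ into $\sU$, and $s$ extends to a lift of this map. If $\gamma'\in\Gamma_0$, then $\gamma\,s(0,\tau_1)$ and $\gamma\gamma's(0,\tau_1)$ lie on the same component over $Y\times\{0\}$. Hence $\phi_{\gamma\gamma'}(0,\tau_1)=\phi_\gamma(0,\tau_1)$ for $\tau_1\ne0$. Letting $\tau_1\to0$ proves \eqref{E:inv} for $\Gamma_0$. The case of $\Gamma_1$ is symmetric.

\subsubsection*{Step 3: finite index}

We show that $\Gamma':=\langle\Gamma_0,\Gamma_1\rangle$ has finite index in $\Gamma$. Put $K=\Lambda_0\cap\Lambda_1$, so that
\begin{equation}\label{E:split}
  L_\bQ \ = \ (M_0\oplus M_1\oplus K)_\bQ .
\end{equation}
The negative index of $K$ is $2e-4\ge0$. As $e$ is odd, it is at least $2$. The dimension of $L^{m,m}$ is the number of tuples in $\{1,\dots,d-1\}^{n+2}$ with sum $(m+1)d$. Counting those made of pairs $(a,d-a)$, we see that it is at least $(d-1)^{m+1}$. So in the three cases \eqref{E:cases} the positive index of $K$ is at least $49-20$, $27-16$ and $32-16$, respectively. Thus $K$ is indefinite of rank at least $5$. By Meyer's theorem it contains isotropic vectors $u,u'$ with $(u,u')\ne0$.

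For $v\in L\cap u^\perp$, consider the Eichler transvection
\[
  E(u,v)\,\alpha \ = \ \alpha-(v,\alpha)u+(u,\alpha)v-\tfrac12(v,v)(u,\alpha)u .
\]
We have $E(u,v+v')=E(u,v)E(u,v')$. If $v\in\Lambda_i$, then $E(u,v)$ is trivial on $M_i$ and restricts to an element of $\Os(\Lambda_i)$; by (iv) it lies in $\Gamma_i$. By \eqref{E:split}, the sum of $\Lambda_0\cap u^\perp$ and $\Lambda_1\cap u^\perp$ has finite index in $L\cap u^\perp$. Therefore $\Gamma'$ contains a subgroup of finite index in the integral points of the unipotent radical of the stabilizer of $\bQ u$. The same holds for the opposite parabolic subgroup, the stabilizer of $\bQ u'$. Since $L\supset U^2$, Theorem \ref{T:RV} shows that $\Gamma'$ has finite index in $\mathrm{O}(L)$, and hence in $\Gamma$.

\subsubsection*{Step 4: uniqueness}

The last step adapts the fact that an orbit of the deck group is a set of uniqueness for bounded functions (\cite{BN}, \cite[Proposition 1.10]{LZ}). By Steps 2 and 3, the numbers $\phi_\gamma(0,0)$ form a finite set. Let $\Pi$ be a nonzero polynomial vanishing on that set. For $x\in\tB$ put
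\[
  \nu(x) \ := \ \sup_{\gamma\in\Gamma}\,\big|\Pi(\phi(\gamma x))\big| .
\]
This is a bounded continuous plurisubharmonic function that descends to $B$, so it is constant. The functions $\Pi\circ\phi_\gamma$ are uniformly bounded on $\Delta^2$ and vanish at the origin. The Schwarz lemma gives
\[
  \nu\big(s(\tau_0,\tau_1)\big) \ \le \ C\max(|\tau_0|,|\tau_1|)
\]
for some constant $C$. Hence $\nu=0$, and $\phi$ takes only finitely many values. As $\tB$ is connected, $\phi$ is constant. This proves Theorem \ref{T:main}. \qed

%------------------------------
\section{Hypersurfaces with two exceptional singularities}\label{S:deg}
%------------------------------

This section contains the proof of Theorem \ref{T:deg}. We construct $F$ in \S\ref{S:F} and verify (i)--(iii) in \S\ref{S:local}. The main point is (iv), proved in \S\ref{S:mon}. There we need the monodromy group exactly, since a subgroup of finite index might fail to contain $g|_{\Lambda_0}$. Part (v) is proved in \S\ref{S:conj}.

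\subsection{Construction of the form}\label{S:F}

Let $\varepsilon=\pm1$ be a sign, to be fixed in \S\ref{S:conj}. In the three cases \eqref{E:cases} we define a weighted homogeneous polynomial $f(x_1,y)$ by
\begin{align*}
  \text{(I)}\quad & f = x_1^2+y_1^3+y_2^7 ,\\
  \text{(II)}\quad & f = x_1^2+y_1^2y_3+y_2^3+y_3^4
     +\textstyle\sum_{j=4}^{n-1}y_j^2+\varepsilon y_n^2 ,\\
  \text{(III)}\quad & f = x_1y_5+y_1^2y_3+y_2^3+y_3^2y_4+y_4^2+y_5^2y_6+y_6^2
     +\textstyle\sum_{j=7}^{n-1}y_j^2+\varepsilon y_n^2 .
\end{align*}
It has degree at most $d$. It has weight $1$ when $(x_1;y_1,\dots,y_n)$ are given the weights $(w;w_1,\dots,w_n)$ equal to
\[
  \big(\tfrac12;\tfrac13,\tfrac17\big),\qquad
  \big(\tfrac12;\tfrac38,\tfrac13,\tfrac14,\tfrac12,\dots,\tfrac12\big),\qquad
  \big(\tfrac34;\tfrac38,\tfrac13,\tfrac14,\tfrac12,\tfrac14,\tfrac12,\dots,\tfrac12\big),
\]
respectively. In each case $(d-1)w>1$. Put $f_\infty(y)=f(0,y)$.

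\begin{lemma}\label{L:sing}
Both $f$ and $f_\infty$ have isolated singularities. Up to adding an even number of squares, $f$ is of type $E_{12}$ in case \emph{(I)}, and of type $Q_{10}$ otherwise. The intersection form on the Milnor lattice of $f_\infty$ is unimodular.
\end{lemma}

\begin{proof}
The singularities $E_{12}$ and $Q_{10}$ are $x_1^2+y_1^3+y_2^7$ and $y_1^2y_3+y_2^3+y_3^4$. In case (III), complete the squares in $y_4$ and $y_6$. This turns $f_\infty$ into the sum of $Q_{10}$, a fourth power and $n-4$ squares. In $f$, the term $x_1y_5$ then absorbs the fourth power. This proves the first two assertions.

Let $\chi$ be the characteristic polynomial of the monodromy of $f_\infty$. The intersection form has determinant $\pm\chi(1)$. So it suffices to show that the order of each eigenvalue has at least two distinct prime factors. The eigenvalues of $Q_{10}$ are the primitive roots of unity of orders $24$ and $3$, and eigenvalues multiply under Thom--Sebastiani sums. In case (I) the eigenvalues of $f_\infty$ have order $21$. In case (II) they are the negatives of those of $Q_{10}$, and have orders $24$ and $6$. In case (III) they are those of $Q_{10}$ multiplied by $-1$ and $\pm\sqrt{-1}$, and have orders $24$, $12$ and $6$.
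\end{proof}

Homogenize $f$ to degree $d$ with the variable $x_0$. For each term that is not symmetric in $x_0$ and $x_1$, add its image under $x_0\leftrightarrow x_1$. Call the result $f^{\mathrm{sym}}$. We set
\[
  F \ := \ f^{\mathrm{sym}}+R(y) ,
\]
where $R$ is a general real linear combination of the monomials in $y$ of degree $d$ and weight greater than $1$. In the chart $x_0=1$ all the added terms have weight greater than $1$, and so do the terms of $x_1^{d-1}\lambda$. Thus
\begin{equation}\label{E:sqh}
  F_\lambda(1,x_1,y) \ = \ f(x_1,y)+(\text{terms of weight}>1)
  \qquad\text{for all }\lambda\in A .
\end{equation}
All the hypersurfaces $X_\lambda:=X_{F_\lambda}$ have the same hyperplane section
\[
  Z \ := \ X_\lambda\cap\{x_1=0\} \ \subset \ \bP^n .
\]

\begin{lemma}\label{L:smooth}
The singular points of $X_F$ are $p_0$ and $p_1$. The only singular point of $Z$ is $p_0$.
\end{lemma}

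\begin{proof}
By Bertini's theorem, a singular point of $X_F$ or of $Z$ is a common zero of the monomials allowed in $R$. So at such a point $y_j=0$ whenever $dw_j>1$. We claim that $y=0$. This is immediate if $d\ge5$.

If $d=4$, only $y_3$ can be nonzero. Then $\partial F/\partial y_3=4y_3^3$, so $y_3=0$. If $d=3$, only $y_2,y_3,y_5$ can be nonzero. No cubic monomial in these three variables occurs in $R$, so $\partial F/\partial y_2=3y_2^2$ and $y_2=0$. The product of $y_4$ or $y_6$ with a quadratic monomial in $y_3,y_5$ has weight $1$, and does not occur in $R$ either. Hence $\partial F/\partial y_4=y_3^2$ and $\partial F/\partial y_6=y_5^2$. This proves the claim, and with it the assertion about $Z$.

If $d\ge4$, the restriction of $F$ to the line $y=0$ is a nonzero multiple of $x_0^2x_1^2(x_0^{d-4}+x_1^{d-4})$. Its only multiple zeros are $p_0$ and $p_1$. If $d=3$, then $\partial F/\partial y_5=x_0x_1$ on that line.
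\end{proof}

\subsection{Proof of (i)--(iii)}\label{S:local}

By \eqref{E:sqh} the germs $F_\lambda(1,\cdot)$ are semi-quasihomogeneous with principal part $f$. They have the same Milnor number, Milnor lattice and monodromy as $f$ \cite{AGV}. Since the Milnor number is constant, the critical point at the origin does not split when $\lambda$ varies. Therefore:
\begin{equation}\label{E:nosplit}
\parbox{0.8\textwidth}{for each $\lambda\in A$ there is a neighborhood of $p_0$ in which $F_{\lambda'}+t_0x_0^d=0$ is smooth, for all $\lambda'$ near $\lambda$ and all $t_0\ne0$.}
\end{equation}
Together with Lemma \ref{L:smooth} and the symmetry, this proves (i).

The Milnor fibres at $p_0$ and $p_1$ are disjoint and lie in balls of $\bP^{n+1}$. Their lattices are given by Lemma \ref{L:sing} and \S\ref{S:vl}. They are nondegenerate, so they embed in $L$, and they are orthogonal. The operator $T_i$ is the identity on $M_i^\perp$. On $M_i$ it is the monodromy of $f$, which has finite order and no eigenvalue $1$. This proves (ii), and shows that
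\begin{equation}\label{E:fixed}
  \Lambda_i \ = \ \ker\,(T_i-1:L\to L) .
\end{equation}

The set $Y$ is constructible. It is open in the classical topology, again because the critical point at the origin does not split. So it is Zariski open. Let $\sU$ be the complement of the closure of
\[
  \{(\lambda,\tau)\ :\ \tau\ne0,\ F_\lambda+\tau^kx_0^d\notin B\} .
\]
It contains $Y\times\{0\}$ by \eqref{E:nosplit}. The monodromy around the irreducible divisor $\tau=0$ is $T_0^k=1$, so the local system extends across it. This proves (iii).

\subsection{Proof of (iv)}\label{S:mon}

We work in the chart $x_1=1$, with the polynomials
\[
  P_\lambda(x_0,y) \ := \ F_\lambda(x_0,1,y) \ = \ P_0(x_0,y)+\lambda(x_0,1,y)
\]
on $\bC^{n+1}$. These are all the perturbations of $P_0$ by affine linear functions. Let $X_\lambda^\circ=X_\lambda\setminus Z$ be the zero set of $P_\lambda$. By Lemma \ref{L:smooth}, $X_\lambda$ is smooth along $Z\setminus\{p_0\}$. So $\lambda\in Y$ if and only if $0$ is not a critical value of $P_\lambda$. Homology has integer coefficients throughout.

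\subsubsection*{Step 1: tameness}

\begin{lemma}\label{L:tame}
The total Milnor number of $P_\lambda$ is finite and independent of $\lambda\in A$.
\end{lemma}

\begin{proof}
The critical points of $P_\lambda$ are the common zeros, away from $x_1=0$, of the $n+1$ forms $\partial F_\lambda/\partial x_0$ and $\partial F_\lambda/\partial y_j$. On $x_1=0$ these forms define the singular locus of $Z$, which is $\{p_0\}$. By B\'ezout's theorem, it suffices to show that $p_0$ is an isolated common zero whose multiplicity is independent of $\lambda$.

By Euler's relation, in the chart $x_0=1$ the forms generate the same ideal as
\[
  d\cdot F_\lambda-x_1\,\partial F_\lambda/\partial x_1,\qquad
  \partial F_\lambda/\partial y_1,\ \dots,\ \partial F_\lambda/\partial y_n .
\]
By \eqref{E:sqh}, the parts of lowest weight are $d\cdot f-x_1f_{x_1}$ and the $f_{y_j}$. At a common zero of the $f_{y_j}$, the weighted Euler relation gives $f=w\,x_1f_{x_1}$. The first equation then reads $(dw-1)\,x_1f_{x_1}=0$, and $dw>1$. If $x_1=0$ we are at a critical point of $f_\infty$. If $f_{x_1}=0$ we are at a critical point of $f$. In both cases the point is the origin.

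So the parts of lowest weight have an isolated common zero. Hence $p_0$ is isolated, and its multiplicity equals theirs \cite[Vol.~I, \S12]{AGV}. This does not depend on $\lambda$.
\end{proof}

\subsubsection*{Step 2: cycles in the affine part}

Let $\lambda\in Y$. A compact cycle in $X_\lambda^\circ$ deforms to the nearby smooth hypersurfaces $F_\lambda+\tau^kx_0^d=0$. It lies in an affine chart, so its class is primitive. This defines a map
\[
  j_\lambda \,:\, H_n(X_\lambda^\circ) \ \to \ \bL_{(\lambda,0)} ,
\]
which takes continuous families of cycles to flat sections. The Milnor lattices at $p_0$ form a local system over $Y$. We continue to write $M_0$ for them and $\Lambda_0$ for their orthogonal complements.

\begin{lemma}\label{L:onto}
The image of $j_\lambda$ is $\Lambda_0$.
\end{lemma}

\begin{proof}
Let $X'$ be a nearby smooth hypersurface, and let $V\subset X'$ be the Milnor fibre at $p_0$. The complement of $V$ is homotopy equivalent to $X_\lambda\setminus\{p_0\}$. The exact sequence
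\[
  H_n(X_\lambda\setminus\{p_0\}) \ \to \ H_n(X') \ \to \
  H_n(V,\partial V)=M_0^\vee
\]
shows that the image of the first map is $M_0^\perp$. In particular, the image of $j_\lambda$ lies in $\Lambda_0$.

Conversely, represent a class in $\Lambda_0$ by some $\alpha\in H_n(X_\lambda\setminus\{p_0\})$. Consider the Gysin sequence of the smooth hyperplane section $Z\setminus\{p_0\}$,
\[
  H_n(X_\lambda^\circ) \ \to \ H_n(X_\lambda\setminus\{p_0\}) \ \to \
  H_{n-2}(Z\setminus\{p_0\}) .
\]
The class $\alpha$ vanishes in $H_n(\bP^{n+1})$, so its image on the right vanishes in $H_{n-2}(\bP^n)$. It remains to show that $H_{n-2}(Z\setminus\{p_0\})\to H_{n-2}(\bP^n)$ is injective.

Let $Z'\subset\bP^n$ be a smooth hypersurface near $Z$, with Milnor fibre $V'$ at $p_0$. As before, there is an exact sequence
\[
  H_{n-1}(Z') \ \to \ H_{n-1}(V',\partial V') \ \to \
  H_{n-2}(Z\setminus\{p_0\}) \ \to \ H_{n-2}(Z') .
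\]
The equation of $Z$ at $p_0$ is semi-quasihomogeneous with principal part $f_\infty$. By Lemma \ref{L:sing}, the map $H_{n-1}(V')\to H_{n-1}(V',\partial V')$ is an isomorphism. It factors through $H_{n-1}(Z')$. So the first map above is surjective, and the last is injective. Finally, $H_{n-2}(Z')\simeq H_{n-2}(\bP^n)$ by the Lefschetz hyperplane theorem.
\end{proof}

\subsubsection*{Step 3: the vanishing lattice}

Let $\sD=A\setminus Y$. For each $z\in\bC^{n+1}$ there is a unique $\lambda$ such that $P_\lambda$ and its differential vanish at $z$. This defines a morphism $\bC^{n+1}\to A$ with image $\sD$. Its fibres are finite by Lemma \ref{L:tame}. Hence $\sD$ is an irreducible hypersurface.

For general $\lambda$, the critical points of $P_\lambda$ are nondegenerate by Sard's theorem. The critical values are also distinct: the differential of a critical value, as a function of $\lambda$, is evaluation at the corresponding critical point. It follows that for a general point $\lambda$ of $\sD$, the hypersurface $X_\lambda^\circ$ has a single node and no other singularity.

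Let $\sV\subset\Lambda_0$ be the set of classes obtained by transporting the vanishing cycles of these nodes, with both signs, to the base point $tx_1$ along paths in $Y$. A small loop around $\sD$ may be pushed to $\tau\ne0$. There it becomes a loop around a hypersurface with one node, so it acts by the Picard--Lefschetz reflection in the vanishing cycle. Such loops generate $\pi_1(Y)$. Since $\sD$ is irreducible, they are all conjugate. Thus $\Gamma_0$ is generated by the reflections in $\sV$, and $\sV$ is a single $\Gamma_0$--orbit. In particular, $\Gamma_0$ acts trivially on $M_0$.

Take $\lambda\in Y$ general. By Lemma \ref{L:tame} and Theorem \ref{T:broughton}, the group $H_n(X_\lambda^\circ)$ is generated by the vanishing cycles of the function $P_\lambda$. These belong to the points where the line $\lambda+\bC x_1$ meets $\sD$. By Lemma \ref{L:onto}, the set $\sV$ therefore generates $\Lambda_0$.

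Finally, by symmetry, $P_0$ has at $p_1$ a semi-quasihomogeneous singularity with principal part $f$. A small general $\lambda$ morsifies it. So $\sV$ contains a distinguished basis of $M_1$. All the hypotheses of Theorem \ref{T:ebeling} now hold, and $\Gamma_0$ acts on $\Lambda_0$ as $\Os(\Lambda_0)$. This proves (iv).

\subsection{Proof of (v)}\label{S:conj}

The point $p_0$ is real. So conjugation preserves its Milnor fibre in $X_b$, and $g$ preserves $M_0$ and $\Lambda_0$.

\subsubsection*{Step 1: the discriminant group}

By Lemma \ref{L:disc} with $S=\bZ h\oplus M_0$, it suffices to arrange that $g$ acts trivially on $M_0^\vee/M_0$. In case (I) this group is trivial. In cases (II) and (III) it has order $3$, so $g$ acts on it by a sign. We show that this sign changes with $\varepsilon$.

Weighted scaling deforms the local equation of $X_b$ at $p_0$, through real equations, to $f=-t$. So we may compute on the fibre $\{f=-1\}$. Write $f=f'+\varepsilon y_n^2$. By \cite{Oka}, the map
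\[
  \{f'=-1\}*\{\varepsilon y_n^2=-1\} \ \to \ \{f=-1\},\qquad
  (z,y_n,r) \ \mapsto \ \big(r\cdot z,\ (1-r)^{1/2}y_n\big),
\]
from the join is a homotopy equivalence. Here $0\le r\le1$, and $r\cdot z$ is the weighted scaling. The map commutes with conjugation. Conjugation exchanges the two points of $\{\varepsilon y_n^2=-1\}$ if $\varepsilon=1$, and fixes them if $\varepsilon=-1$. The substitution $y_n\mapsto\sqrt{-1}\,y_n$ identifies the Milnor lattices for the two values of $\varepsilon$, and under it the two involutions differ by a sign. We fix $\varepsilon$ so that $g$ acts trivially on $M_0^\vee/M_0$. Parts (i)--(iv) hold for either choice.

\subsubsection*{Step 2: the orientation}

The family \eqref{E:bidisc} has trivial monodromy, so it has a single valued period map $(\Delta^*)^2\to D$. This extends holomorphically to $\Delta^2$ by \cite[Theorem 9.5]{G2}. Consider the polarized Hodge structure on $L$ at the origin.

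Multiplying $\tau_0$ by $\exp(2\pi\sqrt{-1}/k)$ changes the period map by $T_0^{\pm1}$. Hence $T_0$ is an automorphism of the Hodge structure at the origin. By \eqref{E:fixed}, $\Lambda_0$ is a Hodge substructure. The involution $g$ exchanges $L^{p,q}$ and $L^{q,p}$ whenever $\tau_0$ and $\tau_1$ are positive real numbers. By continuity it does so at the origin.

The negative index of $\Lambda_0$ is $2e-2$, and $e-1$ is even. By Lemma \ref{L:or}, $g$ preserves the orientation of the maximal negative definite subspaces of $\Lambda_0$. Together with Step 1, this gives $g|_{\Lambda_0}\in\Os(\Lambda_0)$ and completes the proof of Theorem \ref{T:deg}. \qed

\appendix
%------------------------------
\section{Review of vanishing cycles and arithmetic groups}\label{S:app}
%------------------------------

We state here, with our sign conventions, the results from the literature that are used above.

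\subsection{Vanishing lattices}\label{S:vl}

The singularities $E_{12}$ and $Q_{10}$ are two of Arnold's fourteen exceptional unimodal singularities. Their Milnor lattices are $E_8\oplus U^2$ and $E_6\oplus U^2$. The characteristic polynomials of their monodromies are the cyclotomic polynomial of order $42$, and the product of those of orders $24$ and $3$. These data do not change when an even number of squares is added to the equation; see \cite{AGV,Eb2}. The vanishing lattices of the exceptional unimodal singularities are complete in the sense of Ebeling, and his theorem on complete vanishing lattices contains the following.

\begin{theorem}[Ebeling {\cite{Eb1}, \cite[Chapter 5]{Eb2}}]\label{T:ebeling}
Let $\Lambda$ be a nondegenerate even lattice, and let $\sV\subset\Lambda$ be a set of vectors of square $2$. Let $G$ be the group generated by the reflections in $\sV$. Suppose that $\sV$ generates $\Lambda$, is a single $G$--orbit, and contains an isometric copy of a distinguished basis of an exceptional unimodal singularity. Then $G=\Os(\Lambda)$.
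\end{theorem}

The idea of computing a global monodromy group by exhibiting such a singularity in the family, which we use in \S\ref{S:mon}, comes from the proof of the next result.

\begin{theorem}[Beauville {\cite{Be}}]\label{T:beauville}
If $n\ge2$ is even, $d\ge3$ and $(n,d)\ne(2,3)$, then $\Gamma=\Os(L)$.
\end{theorem}

\subsection{Tame polynomials}

\begin{theorem}[Broughton {\cite{Br}}]\label{T:broughton}
Let $P:\bC^{n+1}\to\bC$ be a polynomial whose total Milnor number is finite, and is unchanged by adding small linear functions. Then $P$ is tame; that is, its gradient is bounded away from zero outside a compact set. If moreover $P$ is a Morse function, then the group $H_n$ of a smooth fibre is generated by the vanishing cycles of the critical points.
\end{theorem}

\subsection{Generation by unipotent subgroups}

\begin{theorem}[Raghunathan {\cite{Ra}}, Venkataramana {\cite{Ve}}]\label{T:RV}
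Let $G$ be a connected, absolutely almost simple algebraic group over $\bQ$, of $\bQ$--rank at least two. Let $N^+$ and $N^-$ be the unipotent radicals of two opposite proper parabolic $\bQ$--subgroups. A subgroup of $G(\bZ)$ that contains subgroups of finite index in both $N^+(\bZ)$ and $N^-(\bZ)$ has finite index in $G(\bZ)$.
\end{theorem}

\end{document}
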